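\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thmi}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remi}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\title{Torelli theorems for mod $p$ Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $W$ be the ring of Witt vectors of an algebraically closed field of characteristic $p$. We show that a finite Galois module can determine the special fibre of a variety over $W$. For every prime $p$, a general curve of genus $g\ge2$ over $W$ is determined modulo $p^2$ by the $p$-torsion of its Jacobian if and only if $g\ge 10$. The $p^r$-torsion then determines it exactly modulo $p^{r+1}$. For large $p$ we prove a stronger statement for hypersurfaces, and for other families with large monodromy: it holds for all ordinary members of a fixed open set, apart from finitely many residue classes. The proofs differentiate the mod $p$ Fontaine--Laffaille module along the first arithmetic jet space of the moduli space.
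\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Fix an algebraically closed field $k$ of characteristic $p$, and put $W=W(k)$ and $K=W[1/p]$. For a smooth projective $W$-scheme $X$, integral $p$-adic Hodge theory turns the Galois module $H^n(X_{\bar K},\Z_p)$ into linear algebra. In weights $[0,p-2]$ this dictionary is complete, even in families. Building on \cite{FL82} and \cite{Fal89}, Imai, Kato and Youcis \cite{IKY} identify crystalline $\Z_p$-local systems, prismatic $F$-gauges in vector bundles, and Fontaine--Laffaille modules over any smooth formal $W$-scheme.

These objects are the $p$-adic counterparts of integral variations of Hodge structure. So one is led to the Torelli problem: \emph{how much of $X$ is remembered by the Galois module $H^n(X_{\bar K},\Z/p^r)$?}

The basic example is discouraging. The Tate module of an abelian scheme controls the deformations of a \emph{given} special fibre, but says very little about that fibre. For instance, all canonical lifts of ordinary abelian varieties of a given dimension have the same Tate module. There are also no Frobenius eigenvalues to use, since $k$ is algebraically closed.

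We show that for families lying thinly in their period domains the answer is as strong as possible, already for $r=1$.

\begin{thmi}[see \S\ref{s:curves}]\label{A}
Let $p$ be any prime and let $C$ be a smooth proper curve of genus $g\ge2$ over $W$ whose reduction modulo $p^2$ is general.
\begin{enumerate}
\item Suppose that $g\ge10$. For every smooth proper curve $C'$ over $W$ and every $r\ge1$,
\[
J_C[p^r](\bar K)\simeq J_{C'}[p^r](\bar K)\text{ as Galois modules}
\iff C\otimes W/p^{r+1}\simeq C'\otimes W/p^{r+1}.
\]
\item Suppose that $g\le9$. Then the curves $C'$ with $J_{C'}[p](\bar K)\simeq J_C[p](\bar K)$ have infinitely many non-isomorphic special fibres.
\end{enumerate}
\end{thmi}

Here $J_C$ is the Jacobian, and the isomorphisms need not respect the Weil pairings. Curves over $W/p^2$ are the $k$-points of a smooth irreducible stack of dimension $6g-6$, the Greenberg transform of $\mc M_g$. \emph{General} means lying in a dense open substack, which does not depend on $r$.

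For large $p$ we can treat higher-dimensional varieties. Moreover, we can treat all lifts of the special fibre, and the open set can be chosen independently of $p$.

\begin{thmi}[see \S\ref{ss:hyp}]\label{B}
Let $n\ge3$ and $d\ge10$, and assume that $d\nmid n+2$ or that $d$ is sufficiently large. There are a dense open subscheme $U$ of the moduli space over $\Z$ of smooth hypersurfaces of degree $d$ in $\mathbb P^{n+1}$, and for each prime $p$ a finite set $\Sigma_p\subset U(\bar\F_p)$, with the following property. If $X$ and $Y$ are hypersurfaces over $W$ with ordinary special fibres in $U\smallsetminus\Sigma_p$, then for every $r\ge1$,
\[
H^n(X_{\bar K},\Z/p^r)\simeq H^n(Y_{\bar K},\Z/p^r)\text{ as Galois modules}
\iff X\otimes W/p^{r+1}\simeq Y\otimes W/p^{r+1}.
\]
\end{thmi}

The fibre $U_{\F_p}$ is non-empty for all but finitely many $p$, and its ordinary locus is dense by \cite{Ill90}. Theorem \ref{B} is a case of Theorem \ref{general}. That result passes from a generic Torelli theorem over $\C$ to a mod $p$ Torelli theorem, for any family with large monodromy whose Hodge numbers are large compared with its number of moduli. It also recovers the special fibre for surfaces of degree $d\ge5$ in $\mathbb P^3$, and for curves of genus $g\ge22$, from any lift.

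\begin{remi}
For $k=\bar\F_p$ the Galois group of $K$ is the inertia group of $\Q_p$. So the theorems apply to varieties over unramified extensions of $\Q_p$, and use only the action of inertia. Letting $r$ grow, they show that the $p$-adic representation determines the variety itself. The set $U$, and hence the lower bound on $p$ in Theorem \ref{B}, is not made explicit. We do not treat ramified bases or non-ordinary hypersurfaces.
\end{remi}

\begin{remi} The closest earlier work is the following.
\begin{itemize}
\item Mochizuki \cite{Moc99} recovers a hyperbolic curve over a $p$-adic field from the Galois action on its whole pro-$p$ fundamental group. Theorem \ref{A} uses only the maximal elementary abelian quotient, at the cost of assuming that the curve is general.
\item Lawrence and Venkatesh \cite{LV20} combine $p$-adic period maps with the Ax--Schanuel theorem of Bakker and Tsimerman \cite{BT19} to prove non-density of integral points. They work with rational coefficients and use the centralizer of Frobenius over a finite field.
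\item Dwork and Ogus \cite{DO86} introduced the Serre--Tate parameter of a Jacobian modulo $p^2$, and differentiated it, to show that the canonical lift of a general Jacobian of genus at least $4$ is not a Jacobian. Lemma \ref{dz} is a form of their computation. The use of the Greenberg transform as a jet space follows Buium \cite{Bui96}.
\item Recovering a variety from the tangent space to a period image is the classical method for generic Torelli theorems. Theorem \ref{B} takes the complex theorems of Donagi \cite{Don83} and Voisin \cite{Voi22} as input.
\item Urbanik \cite{Urb22} transfers Ax--Schanuel to large characteristic in order to study ordinary loci of algebraic cycles. The compactness argument in \S\ref{ss:finite} is in the same spirit.
\end{itemize}
\end{remi}

\subsection*{The method}
Let $S$ be a moduli space of dimension $m$. The mod $p$ Fontaine--Laffaille module at a point of $S(W)$ depends only on its image in the $2m$-dimensional jet space $S(W/p^2)$. An isomorphism between two such modules, varying along a curve, is horizontal up to an error lying in the span of the $p$-curvatures. This span is itself horizontal. As $p\to\infty$ we obtain a $2m$-parameter family of algebraic relations between complex periods, and Ax--Schanuel rules this out.

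For a fixed prime we study the image of the jet space directly. For curves, its tangent space is $T+\sigma T$, where $T$ is the tangent space to the Torelli locus and $\sigma T$ is its Frobenius twist. We prove that $\sigma T$ is the largest horizontal subspace of $T+\sigma T$. Thus the image remembers $T$, and so the quadrics through the canonical curve. The proof is a computation, uniform in $p$, with the Mumford curves attached to generalized Petersen graphs. The threshold comes from the fact that, for $g\ge2$, one has $6g-6<g(g+1)/2$ exactly when $g\ge10$.

\subsection*{Notation and terminology}
We write $G_K$ for the absolute Galois group of $K$ and $\sigma$ for the Frobenius of $W$. In characteristic $p$, the operator $\sigma$ raises the entries of a vector or matrix to the $p$-th power, and $\sigma T$ is the span of the image of a subspace $T$. Pullback along the absolute Frobenius is denoted $\Fr^*$, and carries its canonical connection. The reduction of a $W$-point $x$ is $\bar x$. The \emph{monodromy group} of a local system is the identity component of the Zariski closure of the image of $\pi_1$.

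Let $V$ be a vector space with connection over a field with derivations. The largest horizontal (that is, $\nabla$-stable) subspace of a subspace $V_0$ is the intersection of the spaces $V_{i+1}=\ker(V_i\to (V/V_i)\otimes\Omega^1)$. These maps are linear, so this subspace is compatible with extensions of differential fields.

\section{Fontaine--Laffaille modules on the first jet space}\label{s:FL}

\subsection{Setup}\label{ss:setup}
Let $S$ be an integral affine scheme, smooth over $\Z$, with $S_\C$ connected of dimension $m\ge1$. Let $\mc X\to S$ be a polarized smooth projective morphism of relative dimension $n\ge1$. Write $(H,\Fil^\bullet,\nabla)$ for its primitive de Rham cohomology in degree $n$, and $\HH$ for the corresponding variation of Hodge structure on $S_\C$. We assume that the Kodaira--Spencer map $\theta\colon T_S\to\End(\gr H)$ is generically injective.

We are free to shrink $S$, which includes inverting primes. So we assume that:
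\begin{itemize}
\item $S$ has \'etale coordinates $t_1,\dots,t_m$, and the endomorphisms $\theta_j=\theta(\partial/\partial t_j)$ are linearly independent at every point;
\item the Hodge cohomology sheaves and the $\gr^iH$ are free, $H$ is a filtered direct summand of de Rham cohomology, and the order of the torsion in Betti cohomology is invertible on $S$;
\item all primes $p\le(2n+2)^{2m}$ are invertible on $S$.
\end{itemize}

Fix a residue characteristic $p$ of $S$. Let $\phi$ be the Frobenius lift $t_j\mapsto t_j^p$ on the $p$-adic completion of $S$. By \cite[Theorem 6.2]{Fal89}, $H$ is a Fontaine--Laffaille module. That is, the horizontal crystalline Frobenius $\varphi\colon\phi^*H\to H$ is divisible by $p^i$ on $\Fil^i$, and the maps $\varphi_i=p^{-i}\varphi$ induce an isomorphism
\[
\Phi\colon\Fr^*\gr H\xrightarrow{\ \sim\ }H\qquad\text{on }S_{\F_p}.
\]
For $x\in S(W)$, let $M_x=x^*H$ with its divided crystalline Frobenii $\varphi_{x,i}$. Let $L_x$ be the primitive part of $H^n(\mc X_{x,\bar K},\Z_p)$. The Fontaine--Laffaille functor is exact and fully faithful in weights $[0,p-2]$ by \cite{FL82}, and it takes $M_x$ to $L_x$ by \cite{FM87} or \cite[Theorem 5.3]{Fal89}. Hence
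\begin{equation}\label{ff}
\Hom_{G_K}(L_x/p^r,L_y/p^r)=\Hom_{\Fil,\varphi_\bullet}(M_x/p^r,M_y/p^r).
\end{equation}

\subsection{Dependence on the point}
Put $\psi_j=\Phi\circ\Fr^*\theta_j\circ\Phi^{-1}$. These endomorphisms commute, and any product of $n+1$ of them vanishes. Horizontality of $\varphi$ gives
\begin{equation}\label{nablaPhi}
\nabla\Phi=\sum_j t_j^{p-1}\psi_j\Phi\,dt_j .
\end{equation}
Since the $\psi_j$ commute, it follows that they are horizontal. Up to sign they are the $p$-curvatures, and \eqref{nablaPhi} is the local form of the inverse Cartier transform of \cite{OV07}.

For a field $E$ of characteristic $p$, a point $s\in S(E)$ and $u\in E^m$, put
\[
\psi(u)=\sum_j u_j\psi_j,\qquad \Phi_{s,u}=\exp(\psi(u))\circ\Phi_s .
\]
The exponential makes sense as $p>n$. We study two equations. The first is for a filtered map $\gamma\colon H_s\to H_{s'}$ and $u,u'\in E^m$. The second is for a filtered endomorphism $\eta$ of $H_s$ and $u,c\in E^m$:
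\begin{align}
\gamma\circ\Phi_{s,u}&=\Phi_{s',u'}\circ\Fr^*(\gr\gamma),\label{E1}\\
(\eta-\psi(c))\circ\Phi_{s,u}&=\Phi_{s,u}\circ\Fr^*(\gr\eta).\label{E2}
\end{align}

For $x\in S(W)$, define $\delta x\in W^m$ by $(\delta x)_j=(\sigma(t_j(x))-t_j(x)^p)/p$. The map $x\mapsto(\bar x,\delta x\bmod p)$ identifies $S(W/p^2)$ with $S(k)\times k^m$.

\begin{lem}\label{taylor}
Let $x,y\in S(W)$ have images $(s,u)$ and $(s',u')$ in $S(k)\times k^m$.
\begin{enumerate}
\item The morphisms $M_x/p\to M_y/p$ are the filtered solutions $\gamma$ of \eqref{E1}.
\item Suppose that $x\equiv y\bmod p^{r+1}$ with $r\ge1$, and let $c$ be the reduction of $(\delta y-\delta x)/p^r$. Then $M_x/p^r=M_y/p^r$. If $1+p^r\eta$ is a morphism $M_x/p^{r+1}\to M_y/p^{r+1}$, then $\eta$ satisfies \eqref{E2}. Finally, $c=0$ if and only if $x\equiv y\bmod p^{r+2}$.
\end{enumerate}
\end{lem}
\begin{proof}
The ring maps $\sigma\circ x$ and $x\circ\phi$ differ by $p\,\delta x$ on the coordinates. So the Taylor formula for the crystal $H$ gives, for $v\in\Fil^iH$,
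\[
\varphi_{x,i}(x^*v)=\sum_{\alpha\in\mathbb N^m}(\delta x)^\alpha\,\frac{p^{|\alpha|-i}}{\alpha!}\,x^*\varphi(\nabla^\alpha v).
\]
As $i\le p-2$, the terms with $|\alpha|>i$ are divisible by $p$. By Griffiths transversality the others equal $(\delta x)^\alpha x^*\varphi_{i-|\alpha|}(\nabla^\alpha v)/\alpha!$. Thus the $\varphi_{x,i}$ reduce to $\Phi_{s,u}$, which gives (1).

In (2), the coefficients of this integral power series in $\delta x$ agree modulo $p^{r+1}$ for $x$ and $y$. Expanding to first order, $\varphi_{y,i}-\varphi_{x,i}\equiv p^r\psi(c)\varphi_{x,i}$ modulo $p^{r+1}$. The first two claims follow. The last holds because $t_j(x)^p\equiv t_j(y)^p\bmod p^{r+2}$.
\end{proof}

\begin{lem}\label{ode}
Let $\partial$ be a derivation of $E$. If \eqref{E1} holds over $E$, then there are $w,w'\in E^m$ with
\begin{equation}\label{D}
\nabla_\partial\gamma=\psi'(w')\gamma-\gamma\psi(w),
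\end{equation}
where $\psi$ and $\psi'$ are taken at $s$ and $s'$. If \eqref{E2} holds over $E$, then $\eta-\psi(c)$ satisfies \eqref{D} with $s'=s$ and $w'=w$.
\end{lem}
\begin{proof}
By \eqref{nablaPhi}, $\nabla_\partial\Phi_{s,u}=\psi(w)\Phi_{s,u}$ with $w_j=\partial u_j+t_j(s)^{p-1}\partial t_j(s)$. Any map of the form $\Fr^*(-)$ is horizontal. Now differentiate the two equations.
\end{proof}

\subsection{Ordinary points}
To apply Lemma \ref{ode} we need solutions over separable extensions. This is where ordinarity is used. The conjugate filtration $N_i=\Phi_{s,u}(\Fr^*\gr^{\le i}H_s)$ does not depend on $u$, and $\psi_jN_i\subset N_{i-1}$. The point $s$ is \emph{ordinary} if $H_s=N_i\oplus\Fil^{i+1}$ for all $i$.

\begin{lem}\label{sep}
Let $E$ be separably closed and let $s,s'\in S(E)$ be ordinary. If $(\gamma,u,u')$ solves \eqref{E1} over $\bar E$, then $\gamma$ is defined over $E$, and $u,u'$ can be replaced by elements of $E^m$. The same holds for solutions $(\eta,u,c)$ of \eqref{E2}.
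\end{lem}
\begin{proof}
Identify $H_s$ with $\gr H_s$ by means of the spaces $N_i\cap\Fil^i$. Then $\Phi_{s,u}$ is block triangular, and its diagonal part $A_s$ is invertible and independent of $u$. By \eqref{E1}, $\gamma$ respects $N_\bullet$ as well as $\Fil^\bullet$. So it is block diagonal and $\gamma=A_{s'}\Fr^*(\gamma)A_s^{-1}$. This equation defines an \'etale $E$-scheme, so $\gamma$ is defined over $E$. The same argument applies to $\eta$.

The remaining $2m$ unknowns satisfy equations of degree at most $n+1$ over $E$. Cut their solution scheme by general $E$-hyperplanes until it is finite and non-empty. By B\'ezout's theorem it then has length at most $(n+1)^{2m}<p$. Its residue fields are therefore separable over $E$, hence equal to $E$.
\end{proof}

\section{The Torelli theorem at large primes}

\subsection{The main result and a reduction}
Keep the setup of \S\ref{ss:setup}. We make two assumptions on $\HH$.
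\begin{itemize}
\item[(M)] It has rank at least $9$, and its monodromy group $G$ is the full symplectic or special orthogonal group.
\item[(T)] If $s\in S(\C)$ is very general, $s'\in S(\C)$, and $\HH_{s,\Q}\simeq\HH_{s',\Q}$ as Hodge structures, then $s=s'$.
\end{itemize}
Let $\check D$ be the $G$-orbit of the Hodge flag. Put $h=\sum_{i>n/2}\operatorname{rk}\gr^iH$, the rank of the isotropic subbundle $\Fil^{\lfloor n/2\rfloor+1}$.

\begin{thm}\label{general}
Assume \emph{(M)} and \emph{(T)}. There are a dense open $U\subset S$ and finite sets $\Sigma_p\subset U(\bar\F_p)$ such that the following hold for all $p$, and all $x,y\in U(W)$ with ordinary reductions and $\bar x\notin\Sigma_p$.
\begin{enumerate}
\item Suppose that $\dim\check D\ge4m$. If $L_x/p\simeq L_y/p$, then $\bar x=\bar y$.
\item Suppose that $h\ge3m+2$. For every $r\ge1$, we have $L_x/p^r\simeq L_y/p^r$ if and only if $x\equiv y\bmod p^{r+1}$. The isomorphism is then unique up to $(\Z/p^r)^\times$.
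\end{enumerate}
\end{thm}

The hypothesis in (2) implies that in (1), since $\dim\check D\ge h(h-1)/2$. For an open $U\subset S$ we define two constructible sets.
\begin{itemize}
\item $\mc E_1(U,p)\subset (U\times U)_{\F_p}$ consists of the pairs of distinct ordinary points for which \eqref{E1} has a solution with $\gamma$ a filtered isomorphism.
\item $\mc E_2(U,p)\subset U_{\F_p}$ consists of the ordinary points $s$ for which either \eqref{E1} with $s'=s$ has a solution with $\gamma$ non-scalar, or \eqref{E2} has a solution with $\eta$ non-scalar.
\end{itemize}

\begin{prop}\label{finite}
Under the hypothesis of part $(i)$ of Theorem \ref{general}, there is a dense open $U\subset S$ such that $\mc E_i(U,p)$ is finite for all $p$.
\end{prop}

\begin{proof}[Proof that Proposition \ref{finite} implies Theorem \ref{general}]
Let $\Sigma_p$ consist of the first coordinates of $\mc E_1(U,p)$, together with $\mc E_2(U,p)$ in case (2). Part (1) follows from \eqref{ff} and Lemma \ref{taylor}(1). The `if' statement in (2) follows from Lemma \ref{taylor}(2).

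Let $\gamma\colon M_x/p^r\to M_y/p^r$ be an isomorphism, so that $\bar x=\bar y$. We show by induction on $r$ that $x\equiv y\bmod p^{r+1}$ and $\gamma\in(\Z/p^r)^\times$. If $r=1$, then $\gamma$ is a scalar $\lambda\in k^\times$, and \eqref{E1} says that $\exp\psi(u'-u)=\lambda^{1-p}$. The left side is unipotent, so $\lambda\in\F_p^\times$ and $u=u'$.

To pass from $r$ to $r+1$, rescale so that $\gamma=1+p^r\eta$. By Lemma \ref{taylor}(2) and the choice of $\Sigma_p$, the map $\eta$ is a scalar. Then \eqref{E2} says that $\psi(c)=\eta-\eta^p$. The left side is nilpotent, so $\eta\in\F_p$ and $c=0$.
\end{proof}

\subsection{Preliminaries in characteristic zero}
We use the following form of the Ax--Schanuel theorem. It follows from \cite[Theorem 1.1]{BT19} applied to the Zariski closure in question.

\begin{thm}[Bakker--Tsimerman]\label{AS}
Let $Y$ be a smooth connected complex variety with a polarized integral variation of Hodge structure, and let $\check D_Y$ be the orbit of the Hodge flag under the monodromy group. Let $y\colon\Delta\to Y$ be a non-constant holomorphic disc with Zariski dense image, and let $\mc F\colon\Delta\to\check D_Y$ be its Hodge flag in a flat frame. Then the Zariski closure of the image of $(y,\mc F)$ has dimension at least $\dim\check D_Y+1$.
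\end{thm}

Call $s\in S(\C)$ \emph{generic} if $\mc O(S)\to\C$ is injective. The conjugation argument in the next proof is as in \cite{KOU23}.

\begin{lem}\label{mon}
Let $Y$ be a smooth connected complex variety, $y\in Y$, and let $\pi,\pi'\colon Y\to S_\C$ be non-constant morphisms.
\begin{enumerate}
\item If $s=\pi(y)$ is generic, then $\pi^*\HH$ has monodromy group $G$.
\item If moreover $s'=\pi'(y)$ is generic and $s'\neq s$, then $\pi^*\HH\oplus\pi'^*\HH$ has monodromy group $G\times G$.
\end{enumerate}
\end{lem}
\begin{proof}
The dimensions of these groups can be computed $\ell$-adically. So they do not change if we conjugate all the data by an automorphism of $\C$. Such automorphisms act transitively on generic points. We may therefore assume that $s$ is Hodge generic and that (T) applies to it.

By \cite[Theorem 1]{And92}, the monodromy group of a variation is normal in its generic Mumford--Tate group. For $\pi^*\HH$ the latter is that of $\HH$, and so contains $G$. Thus the monodromy group is $G$ or trivial. If it were trivial, the period map of $\pi^*\HH$ would be locally constant, by the theorem of the fixed part \cite{Sch73}. This contradicts the injectivity of $\theta$, and (1) follows.

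Suppose that (2) fails. By Goursat's lemma, the monodromy Lie algebra is the graph of an isomorphism $\iota\colon\mathfrak g_s\to\mathfrak g_{s'}$ of Lie algebras over $\Q$. By normality it is a Hodge substructure, so $\iota$ matches the elements defining the Hodge gradings. As the rank is at least $9$, every automorphism of $\mathfrak g_\C$ preserves the standard representation. Hence $\iota$ is induced by an isomorphism $\HH_s\to\HH_{s'}$ over $\C$, and therefore by one over $\Q$. This isomorphism respects the Hodge gradings, contradicting (T).
\end{proof}

\begin{lem}\label{fixed}
Let $\gamma$ be a non-scalar endomorphism of $V=\HH_{s,\C}$. The flags preserved by $\gamma$ have codimension at least $h-2$ in $\check D$.
\end{lem}
\begin{proof}
The dimension of the set of preserved flags is an upper semicontinuous $G$-invariant function on $\mathbb P(\End(V)/\C)$. So it attains its maximum at a point fixed by a Borel subgroup. The representation $\End(V)/\C$ is the sum of two non-isomorphic irreducible representations. In $V\otimes V$ their highest weight vectors are $e_1\otimes e_1$ and $e_1\wedge e_2$. So we may assume that $\gamma$ has image $I$ and kernel $I^\perp$, where $I$ is isotropic of dimension $1$ or $2$.

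Let $F$ be the $h$-dimensional isotropic member of a flag preserved by $\gamma$. Either $F\subset I^\perp$ or $F\cap I\ne0$. In both cases some line in $I$ is orthogonal to $F$. The isotropic lines orthogonal to a given $F$ have codimension at least $h-1$ among all isotropic lines. As $G$ is transitive on isotropic lines, the flags with $F$ orthogonal to a given isotropic line have codimension at least $h-1$ in $\check D$. Finally, $\dim\mathbb P(I)\le1$.
\end{proof}

\subsection{Proof of Proposition \ref{finite}}\label{ss:finite}
Choose dense opens $U_1\supset U_2\supset\cdots$ such that every non-zero function on $S$ is invertible on some $U_\nu$. Suppose that for each $\nu$ there is a prime $p_\nu$ with $\mc E_1(U_\nu,p_\nu)$ infinite.

This set then contains a non-closed point. Its residue field is finitely generated and not algebraic over $\F_{p_\nu}$, so it has a non-zero derivation. Extend this to the separable closure $E_\nu$. By Lemmas \ref{sep} and \ref{ode}, we obtain the following data over the differential field $E_\nu$:
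\begin{itemize}
\item distinct points $s,s'$ of $S$ with $(\partial s,\partial s')\ne0$;
\item commuting nilpotent horizontal endomorphisms $\psi_1,\dots,\psi_m$ of $H_s$, and likewise $\psi'_1,\dots,\psi'_m$ of $H_{s'}$;
\item vectors $w,w'$ and a filtered isomorphism $\gamma\colon H_s\to H_{s'}$ satisfying \eqref{D}.
\end{itemize}
In a basis of $H$, these conditions are finitely many differential equations and inequations which do not depend on $\nu$. So such data exist over a non-principal ultraproduct of the $E_\nu$. This field has characteristic zero, and both $s$ and $s'$ are injective on $\mc O(S)$.

By Seidenberg's theorem \cite{Sei58}, every finitely generated differential field of characteristic zero embeds into the meromorphic functions on a disc $\Delta$. Apply this to the field generated by the data, and shrink $\Delta$ so that the data are holomorphic and $\gamma$ is invertible. We get a non-constant map $(s,s')\colon\Delta\to S(\C)^2$. Outside a countable subset of $\Delta$, its two components are generic and distinct. Shrinking again, we may assume that it lands in the smooth locus $Y$ of the Zariski closure of its image.

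In flat frames the $\psi_j$ and $\psi'_j$ are constant. If $\omega,\omega'$ are primitives of $w,w'$, then \eqref{D} gives
\begin{equation}\label{solve}
\gamma=\exp(\psi'(\omega'))\,\gamma_0\,\exp(-\psi(\omega))
\end{equation}
with $\gamma_0$ constant. So $\gamma$ takes values in an algebraic variety of dimension at most $2m$. The Hodge flags satisfy $\mc F'=\gamma\mc F$.

If $s$ and $s'$ are both non-constant, then $\check D_Y=\check D\times\check D$ by Lemma \ref{mon}. The tuple $(s,s',\mc F,\mc F')$ is determined by $(s,s')$, $\gamma$ and $\mc F$. So Theorem \ref{AS} gives
\[
2\dim\check D+1\le 2m+2m+\dim\check D.
\]
If only one of them is non-constant, then $\check D_Y=\check D$ and the moving flag is determined by $\gamma$. This gives $\dim\check D+1\le m+2m$. Both inequalities contradict $\dim\check D\ge4m$.

For $\mc E_2$, pass to a subsequence on which the same one of the two equations occurs, and argue in the same way. We obtain a non-constant disc $s$ through a generic point, and a non-scalar endomorphism $\gamma$ or $\eta$ preserving $\mc F$. It is given either by \eqref{solve} or by
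\[
\eta=\psi(c)+\exp(\psi(\omega))\,\eta_0\,\exp(-\psi(\omega)).
\]
In both cases it takes values in a variety of dimension at most $2m$. By Theorem \ref{AS} and Lemmas \ref{mon} and \ref{fixed},
\[
\dim\check D+1\le m+2m+\dim\check D-(h-2).
\]
This contradicts $h\ge3m+2$. \qed

\subsection{Application to hypersurfaces}\label{ss:hyp}
\begin{proof}[Proof of Theorem \ref{B}]
Let $S$ be an affine open in the moduli space over $\Z[1/d]$ of hypersurfaces without automorphisms. The map $\theta$ is injective by Griffiths' infinitesimal Torelli theorem, and (M) holds by \cite{Bea86}. Condition (T) is the generic Torelli theorem with rational coefficients, as stated in the introduction of \cite{Voi22}. In our range it is due to \cite{Don83} if $d\nmid n+2$, and to \cite{Voi22} if $d\mid n+2$ and $d$ is large.

For even $n$, the module $H^n(X_{\bar K},\Z/p^r)$ is the sum of its primitive part and $\Z/p^r(-n/2)$. The second summand can be cancelled by the Krull--Schmidt theorem. Also, isomorphisms of our hypersurfaces over $W/p^{r+1}$ are linear, since their Picard groups are generated by $\mc O(1)$. So it remains to check that $h\ge3m+2$.

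Write $(1+t+\dots+t^{d-2})^{n+2}=\sum\nu_jt^j$. Then $m=\nu_d$, and $\gr^{n-j}H$ has rank $\nu_{(j+1)d-n-2}$. For $n=3$ we have $2h=d^4-5d^3+10d^2-10d+4$ and $m=\binom{d+4}4-25$, so
\[
8(h-3m)=3d^3(d-10)+5(d-9)^2+187.
\]
For $n=4$ we have $\nu_{2d-6}=\binom{2d-1}5-6\binom d5$ and $m=\binom{d+5}5-36$, so
\[
120(\nu_{2d-6}-3m)=d^4(23d-225)+d(215d^2-1275d-418)+12480.
\]
For $d\ge10$ these formulas give the claim when $n\le4$.

Increasing $n$ by one replaces $\nu_j$ by $\sum_{i=0}^{d-2}\nu_{j-i}$. The sequence $(\nu_j)$ is log-concave, so $\nu_{j-i}/\nu_j$ is non-decreasing in $j$. Hence both $\nu_d$ and $\nu_{2d-6}/\nu_d$ are non-decreasing in $n$, and $\nu_{2d-6}\ge3m+2$ for all $n\ge4$. Finally, $j=\lceil n/2\rceil d-n-2$ lies between $2d-6$ and the middle degree $(n+2)(d-2)/2$. Therefore $h\ge\nu_j\ge\nu_{2d-6}$.
\end{proof}

Theorem \ref{general}(1) applies in further cases. For surfaces of degree $d\ge5$ in $\mathbb P^3$, condition (T) is again Donagi's theorem, and $\dim\check D\ge\nu_{d-4}\nu_{2d-4}\ge4m$. For curves of genus $g\ge22$, condition (T) is \cite{BP89}, and $g(g+1)/2\ge4(3g-3)$.

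\section{The Torelli theorem for curves}\label{s:curves}

From now on $p$ is any prime and $m=3g-3$. We write $M_g(A)$ for the $g\times g$ matrices with entries in $A$.

\subsection{Serre--Tate parameters modulo $p^2$}
Let $C/W$ have ordinary reduction, and choose a basis of the Tate module of $J_C(k)$. Then $J_C[p^\infty]$ is an extension of $(\Q_p/\Z_p)^g$ by $\mu_{p^\infty}^g$. It is classified by the symmetric Serre--Tate matrix $q(C)\in M_g(1+pW)$; see \cite{Kat81}. The Galois module $J_C[p^r](\bar K)$ is the extension given by the Kummer classes of the entries. As $k$ is algebraically closed,
\[
W^\times/(W^\times)^{p^r}=(1+pW)/(1+p^{r+1}W),
\]
also when $p=2$, and this group injects into $H^1(G_K,\mu_{p^r})$. This already proves the implication `$\Leftarrow$' in Theorem \ref{A}(1). For $r=1$ we identify the group with $k$ by $a\mapsto(\sigma(a)/a^p-1)/p$, which sends $1+pb$ to $\bar b^p$.

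Choose a smooth affine formal $W$-scheme $\mc S$ with an \'etale surjection to the ordinary locus of $\mc M_g$. We may arrange that $\mc S$ has \'etale coordinates $t_j$, that the \'etale quotient of $J[p]$ has a basis, and that the extension class of $J[p]$ is given by units $q_{ij}$ on $\mc S$. Put $\theta=(d\log q_{ij})$ on $\mc S_k$, and write $\theta=\sum_j\theta_j\,dt_j$. Let $T$ be the span of the matrices $\theta_j$.

The identification $J[p]^0\simeq\mu_p^g$ gives a basis $\omega_1,\dots,\omega_g$ of differentials. By \cite[Theorem 3.7.1]{Kat81}, the form $d\log q_{ij}$ is the Kodaira--Spencer image of $\omega_i\omega_j$. So for non-hyperelliptic $s\in\mc S(k)$, the space $T_s$ has dimension $m$. It is spanned by the matrices $vv^t$ with $[v]$ on the canonical curve $C_s\subset\mathbb P^{g-1}$.

Call $s$ \emph{good} if $C_s$ is non-hyperelliptic, has no automorphisms, and is cut out by quadrics. For $g\ge10$ a general point is good, by Petri's theorem \cite{SD73}. For good $s$,
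\begin{equation}\label{rank1}
\text{the rank one matrices in $T_s$ are exactly the $vv^t$ with $[v]\in C_s$.}
\end{equation}

Put $\mc J=\mc S_k\times\mathbb A^m$, with coordinates $u_j$ on the second factor. As in \S\ref{s:FL}, we have $\mc J(k)=\mc S(W/p^2)$, and $\mc J$ is \'etale over the Greenberg transform of $\mc M_g$.

\begin{lem}\label{dz}
The extension class of $J[p](\bar K)$ is given by a morphism $z\colon\mc J\to M_g$ of the form $z(s,u)=z_0(s)+\sum_ju_j\,\sigma\theta_j(s)$, and
\[
dz=\sum_j\sigma\theta_j\,(du_j+t_j^{p-1}dt_j)-\sum_j\theta_j\,dt_j .
\]
In particular, the image of $dz$ is $T+\sigma T$.
\end{lem}
\begin{proof}
Let $\phi$ be the Frobenius lift $t_j\mapsto t_j^p$, and let $q$ be one of the $q_{ij}$. For $x\in\mc S(W)$, Taylor's formula gives $\sigma(q(x))\equiv\phi(q)(x)+p\sum_j u_j(\partial q/\partial t_j)(x)^p$ modulo $p^2$. This is the first claim, where the entries of $z_0$ are $(\phi(q)/q^p-1)/p$. Modulo $p$, the differential of such an entry is $p^{-1}\phi^*d\log q-d\log q$. This gives the second claim.
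\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(2)]
The map $z$ takes values in symmetric matrices, and $6g-6>g(g+1)/2$ for $2\le g\le9$. So all components of all fibres of $z$ have positive dimension. Near a general point the $\theta_j$ are linearly independent, and so these fibres inject into $\mc S_k$.
\end{proof}

\subsection{Reduction to a non-degeneracy statement}
The following is proved in \S\ref{s:mumford}. We give $M_g\otimes\mc O$ the trivial connection, for which $\sigma T$ is horizontal.

\begin{prop}\label{nondeg}
Let $g\ge10$. At every generic point of $\mc S_k$:
\begin{enumerate}
\item $T\cap\sigma T=0$;
\item $\sigma T$ is the largest horizontal subspace of $T+\sigma T$.
\end{enumerate}
\end{prop}

\begin{lem}\label{gen}
Let $g\ge10$. A general point $x\in\mc J(k)$ lies over a good point $s$ and has the following properties.
\begin{enumerate}
\item Suppose that $z(x)=\alpha z(y)\beta$, where $\alpha,\beta\in\mathrm{GL}_g(\F_p)$ and $y\in\mc J(k)$ lies over $s'$. Then $s'$ is good and $T_s=\alpha T_{s'}\beta$.
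\item Let $\lambda$ be a linear endomorphism of $M_g$ defined over $\F_p$. If $\lambda(z(x))$ or $\lambda(z(x)+\sigma z(x))$ lies in $\sigma T_s$, then $\lambda(T_s)=0$.
\item $z(x)v\ne0$ for all non-zero $v\in\F_p^g$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $\mc J^\circ\subset\mc J$ be a dense open set on which $s$ is good and $T+\sigma T$ has rank $2m$. The map $z$ is unramified there, by Lemma \ref{dz}. Let $Z$ be the reduced closure of the union of the finitely many sets $\alpha z(\mc J)\beta$. It has pure dimension $2m$, while $z(\mc J\smallsetminus\mc J^\circ)$ has smaller dimension.

So there is a smooth dense open $Z^\circ\subset Z$, stable under all pairs $(\alpha,\beta)$, with $z^{-1}(Z^\circ)\subset\mc J^\circ$. We may assume that the largest horizontal subsheaf $\mc K$ of the tangent bundle $T_{Z^\circ}\subset M_g\otimes\mc O$ is a subbundle. The map $z$ is \'etale over $Z^\circ$, so $z^*T_{Z^\circ}=T+\sigma T$. Proposition \ref{nondeg}(2) now gives $z^*\mc K=\sigma T$. If $z(x)\in Z^\circ$, we conclude that
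\[
\sigma T_s=\mc K_{z(x)}=\alpha\,\mc K_{z(y)}\,\beta=\sigma(\alpha T_{s'}\beta).
\]

(2) There are finitely many $\lambda$, and the hypothesis is a closed condition on $\mc J^\circ$. Suppose it holds on a whole component. We have $d(\sigma z)=0$ and $\sigma T$ is horizontal, so differentiating gives $\lambda(T+\sigma T)\subset\sigma T$. Since $\lambda$ commutes with $\sigma$, the inclusion $\lambda(\sigma T)\subset\sigma T$ gives $\lambda(T)\subset T$. Thus $\lambda(T)\subset T\cap\sigma T=0$.

(3) If $zv=0$ on a component, then $Tv=0$ there. This forces $v=0$, as $C_s$ spans $\mathbb P^{g-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(1)]
Let $C$ correspond to a point $x\in\mc S(W)$ whose image in $\mc J(k)$ is as in Lemma \ref{gen}, and put $s=\bar x$. Suppose that $J_C[p^r](\bar K)\simeq J_{C'}[p^r](\bar K)$. In particular $C'$ has genus $g$.

\emph{Step 1: the Serre--Tate matrices.} The Jordan--H\"older factors of $J_{C'}[p](\bar K)$ have order $p$. Taking schematic closures, $J_{C'}[p]$ is an iterated extension of group schemes of order $p$ over $W$. These are \'etale or multiplicative by \cite{TO70}. So $C'$ has ordinary reduction, and comes from a point $y\in\mc S(W)$.

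Consider the subgroup of $J_C[p^r](\bar K)$ on which $G_K$ acts by the cyclotomic character. It contains the direct summand $\mu_{p^r}^g$, and its $p$-torsion is $\mu_p^g$. This is clear for odd $p$, and follows from Lemma \ref{gen}(3) for $p=2$. So the subgroup equals $\mu_{p^r}^g$, and our isomorphism matches the connected parts. Writing $1+pW$ additively as a $\Z_p$-module, we get $\alpha,\beta\in\mathrm{GL}_g(\Z_p)$ with
\begin{equation}\label{qq}
q(x)\equiv\alpha\,q(y)\,\beta\pmod{1+p^{r+1}W}.
\end{equation}

\emph{Step 2: the special fibre.} By Lemma \ref{gen}(1) we have $T_s=\alpha T_{\bar y}\beta$. Comparing the column spaces and the row spaces of rank one matrices, \eqref{rank1} gives $C_s=\alpha C_{\bar y}=\beta^tC_{\bar y}$. So the special fibres are isomorphic. As $\mc S$ is \'etale over $\mc M_g$, we may choose $y$ with $\bar y=s$, and use the same basis of the Tate module for $x$ and $y$. With this choice $\alpha$ and $\beta^t$ preserve $C_s$, and so they are scalar modulo $p$.

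\emph{Step 3: the lift.} We show by induction on $i=1,\dots,r$ that $x\equiv y\bmod p^{i+1}$, and that $\alpha$ and $\beta$ are mutually inverse scalars modulo $p^i$.

By Step 2, $z(y)=cz(x)$ with $c\in\F_p^\times$. By Lemma \ref{dz}, $(c-1)z(x)=z(y)-z(x)$ lies in $\sigma T_s$. Lemma \ref{gen}(2) gives $c=1$. Since the $\sigma\theta_j(s)$ are independent, $x\equiv y\bmod p^2$.

Suppose the claim holds for some $i<r$. After rescaling, $\alpha=1+p^i\xi$ and $\beta=1+p^i\zeta$. Write $t_j(x)-t_j(y)=p^{i+1}\varepsilon_j$, and put $\lambda(A)=\bar\xi A+A\bar\zeta$. By \eqref{qq}, $q(x)-q(y)$ equals $p^i(\xi q(y)+q(y)\zeta)$ modulo $1+p^{i+2}W$. Modulo $p^{i+2}$, the power $(1+pb)^{p^i}$ is $1+p^{i+1}b$ for odd $p$, and $1+2^{i+1}(b+b^2)$ for $p=2$. We obtain
\[
\sigma\Big(\sum_j\bar\varepsilon_j\theta_j(s)\Big)=
\begin{cases}\lambda(z(x))&\text{if }p>2,\\ \lambda(z(x)+\sigma z(x))&\text{if }p=2.\end{cases}
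\]
By Lemma \ref{gen}(2), $\bar\xi vv^t=-vv^t\bar\zeta$ for all $[v]\in C_s$. So every such $v$ is an eigenvector of $\bar\xi$. As $C_s$ is irreducible and spans $\mathbb P^{g-1}$, the matrix $\bar\xi$ is scalar, and then $\bar\zeta=-\bar\xi$. Hence $\lambda=0$ and all $\bar\varepsilon_j$ vanish. This completes the induction.
\end{proof}

\section{Periods of Mumford curves}\label{s:mumford}

In this section we prove Proposition \ref{nondeg} by expanding $\theta$ at a maximally degenerate curve.

\subsection{A product formula}
Let $\Gamma$ be a connected simple trivalent graph of genus $g$. It has $m$ edges. Put $R=k[[q_e]]$, with one variable for each edge, and let $\mathfrak m$ be its maximal ideal and $\Lambda$ its fraction field. We view elements of $H_1=H_1(\Gamma,\Z)$ as functions on oriented edges, and elements of $H_1\otimes H_1$ as functions on pairs of oriented edges.

We recall the curve attached to $\Gamma$; see \cite{Mum72}, \cite{IN97} and \cite{Ich00}. Attach to each vertex a projective line over $k$, with one marked point for each of its three half-edges. For a half-edge $\epsilon$, choose a coordinate $t_\epsilon$ vanishing at its marked point and taking the values $1,\infty$ at the other two. Along each edge $e=\{\epsilon,\bar\epsilon\}$ of the universal covering tree, identify the two lines over $\Lambda$ by $t_\epsilon t_{\bar\epsilon}=q_e$. Then $\pi_1(\Gamma)$ acts on the resulting line as a Schottky group over the completion $\hat\Lambda$ of $\Lambda$ for the $\mathfrak m$-adic valuation. The quotient Mumford curve has genus $g$. Its Jacobian is $\Hom(H_1,\mathbb G_m)/H_1$, for a symmetric period pairing $Q\colon H_1\otimes H_1\to\hat\Lambda^\times$.

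On the line of each vertex $v$ of $\Gamma$ choose distinct unmarked $k$-points $x_v,y_v$. For an edge $e$ of the tree from $v$ to $w$, put $\partial_xe=[x_w]-[x_v]$ and $\partial_ye=[y_w]-[y_v]$. Let $\langle\ ,\ \rangle$ be the cross-ratio pairing on degree zero divisors with disjoint supports. The formula of Manin and Drinfeld \cite{MD73} states that
\[
Q(\alpha\otimes\beta)=\prod_{\rho\in\pi_1(\Gamma)}\langle[\alpha x]-[x],\,[\rho\beta y]-[\rho y]\rangle\qquad(\alpha,\beta\in\pi_1(\Gamma)).
\]
Breaking the divisors up along edges, we get for $\kappa\in H_1\otimes H_1$
\begin{equation}\label{MD}
Q(\kappa)=\prod_{(e,e')}\langle\partial_xe,\partial_ye'\rangle^{\kappa(e,e')},
\end{equation}
where $(e,e')$ runs over the $\pi_1(\Gamma)$-orbits of ordered pairs of edges of the tree. The cross-ratio is $q_e$ times a unit of $R$ if $e=e'$, and is a unit otherwise.

Call $\kappa$ \emph{separated} if it is symmetric and $\kappa(e,e')=0$ whenever $e$ and $e'$ have a common vertex. An example is $Z\cdot Z'=Z\otimes Z'+Z'\otimes Z$ for disjoint circuits $Z,Z'$. A separated $\kappa$ has zero diagonal in the basis of $H_1$ given by a spanning tree. So $\kappa=\kappa_0+\kappa_0^t$ for some $\kappa_0$, and $Q(\kappa)=Q(\kappa_0)^2$. Only disjoint pairs of edges contribute to \eqref{MD}, so we may specialize $y$ to $x$. Hence
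\[
f_\kappa:=\prod_{\{e,e'\}}\langle\partial_xe,\partial_xe'\rangle^{\kappa(e,e')}=\pm Q(\kappa_0),
\]
where the product is now over unordered pairs.

By a \emph{path} we mean an unoriented path in $\Gamma$ of positive length without backtracking. A path $\gamma$ can be prolonged by two edges $e_1,e_2$ at one end, and by two edges $e'_1,e'_2$ at the other. We orient these outwards. Call $\gamma$ \emph{active} for $\kappa$ if some $\kappa(e_i,e'_j)$ is non-zero. Write $q^\gamma$ for the product of the $q_e$ along $\gamma$.

\begin{lem}\label{expand}
Let $\kappa$ be separated. Then $f_\kappa=\prod_{\gamma\text{ active}}(1+q^\gamma h_\gamma)$, where $h_\gamma\in R$ involves only the variables of $\gamma$ and of its four prolonging edges. If no proper subpath of $\gamma$ is active, then $h_\gamma(0)\in\kappa(e_1,e'_1)\cdot k^\times$.
\end{lem}
\begin{proof}
Group the pairs of disjoint edges of the tree according to the path $\gamma$ joining them. On the lines at the two ends of $\gamma$, use the coordinates $\tau,\tau'$ of the form $1/t_\epsilon$ with poles in the direction of $\gamma$. Then $1/\tau=M(\tau')$. Here $M$ is a composite of the multiplications by $q_e$ for $e$ in $\gamma$, and of constant M\"obius maps regular at $0$. So $M(R)\subset\mathfrak m$, and there is $c_\gamma\in k^\times$ with
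\[
M(\tau'_1)-M(\tau'_2)\in q^\gamma(\tau'_1-\tau'_2)(c_\gamma+\mathfrak m)\qquad(\tau'_1,\tau'_2\in R).
\]
The cross-ratio of two points with $\tau$-coordinates $\tau_1,\tau_2\in R$ and two points with $\tau'$-coordinates $\tau'_1,\tau'_2\in R$ is
\[
1-\frac{(\tau_1-\tau_2)(M(\tau'_1)-M(\tau'_2))}{(1-\tau_1M(\tau'_2))(1-\tau_2M(\tau'_1))}.
\]
Therefore $\langle\partial_xe_i,\partial_xe'_j\rangle\in1-q^\gamma(c_\gamma d_id'_j+\mathfrak m)$. Here $d_i$ is the difference of the values of $\tau$ at the marked point of $e_i$ and at the base point, and $d'_j$ is defined likewise. Only the stated variables occur. This proves the first claim.

If no proper subpath is active, the cycle condition gives $\kappa(e_i,e'_j)=(-1)^{i+j}\kappa(e_1,e'_1)$. The second claim follows, since $d_1-d_2$ and $d'_1-d'_2$ are $\pm1$.
\end{proof}

\subsection{Generalized Petersen graphs}
Put $N=g-1\ge9$. Let $\Gamma$ have vertices $o_i,v_i$ for $i\in\Z/N$, and edges
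\[
a_i\colon o_i\to o_{i+1},\qquad s_i\colon o_i\to v_i,\qquad b_i\colon v_{i-1}\to v_{i+1}.
\]
It has genus $g$. For $g=11$ it is the dodecahedron. We use the same letter for an edge and its variable. The graph contains the pentagons
\[
P_i=a_{i-1}+a_i+s_{i+1}-b_i-s_{i-1},
\]
with vertices $o_{i-1},o_i,o_{i+1},v_{i+1},v_{i-1}$. Taking indices in $\Z$ gives an infinite cyclic cover of $\Gamma$. The \emph{displacement} of a path is the absolute difference of the indices of the endpoints of a lift to this cover.

\begin{lem}\label{linear}
For each edge $e$ there is a separated element whose series $f_e$ has as linear term a non-zero multiple of $q_e$. If $e=b_j$, the only quadratic monomials of $f_e$ involving an $a$-variable are of the form $a_ia_{i+1}$.
\end{lem}
\begin{proof}
For $\kappa=P_0\cdot Z$, an active path joins $P_0$ to $Z$. By Lemma \ref{expand} and rotation, it suffices to find circuits $Z$ disjoint from $P_0$ and joined to it by a single edge of each type. The neighbours of $P_0$ are $o_{\pm2}$, $v_{\pm3}$ and $v_0$. For $a_1$ take $P_3$, and for $b_2$ take $P_4$. For $s_0$ take the circuit
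\[
(v_0,v_2,\dots,v_{N-2})\ \text{ if $N$ is even},\qquad
(v_0,v_2,v_4,o_4,o_5,v_5,v_7,\dots,v_{N-2})\ \text{ if $N$ is odd}.
\]
For the last claim, the edge $b_2$ is prolonged only by edges of types $b$ and $s$. A path from $P_0$ to $P_4$ has displacement at least $2$. If it has length $2$ and contains an $a$-edge, it is therefore $a_ia_{i+1}$.
\end{proof}

\begin{lem}\label{cubic}
There is a separated $\kappa$ with $f_\kappa=1+F_2+F_3+\cdots$, where $F_i$ is homogeneous of degree $i$, such that:
\begin{enumerate}
\item $F_2$ involves only $b$-variables;
\item every monomial of $F_3$ involving an $a$-variable has one of the forms
\[
a_ia_{i+1}a_{i+2},\qquad b_{i-1}s_ia_i,\qquad a_{i-1}s_ib_{i+1},\qquad s_ia_is_{i+1};
\]
\item $a_1a_2a_3$ and $b_2s_3a_3$ occur in $F_3$ with non-zero coefficients.
\end{enumerate}
The same holds after any rotation of the indices.
\end{lem}
\begin{proof}
It suffices to find a separated $\kappa$ with the following two properties.
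\begin{itemize}
\item[(a)] Every active path of length at most $3$ has displacement at least $3$, or is $s_ia_is_{i+1}$.
\item[(b)] $\kappa(a_0,a_4)=\pm1$ and $\kappa(b_0,a_4)=\pm1$.
\end{itemize}
Indeed, by (a) the active paths of length at most $2$ consist of two $b$-edges, and these are not prolonged by $a$-edges. The active paths of length $3$ containing an $a$-edge are among those listed in (2). The two paths in (3) have no active proper subpath, and are prolonged by the pairs in (b). So Lemma \ref{expand} gives (1)--(3).

For $N\ge10$ take $\kappa=P_0\cdot P_5$. The lifts of the vertices of $P_5$ have indices of absolute value at least $4$, which gives (a). Property (b) is clear.

For $N=9$, define $\chi\colon\Z/9\to\{\pm1\}$ by $\chi(j)=(-1)^j$ for $|j|\le4$. Put $B=\sum b_i$ and
\[
\kappa=\frac12\Big(B\otimes B-\sum_{i,j\in\Z/9}\chi(i-j)\,P_i\otimes P_j\Big).
\]
This is symmetric, and it is integral because $\sum P_i\equiv B\bmod 2$. Let $e,e'$ be edges of the cyclic cover containing vertices whose indices differ by at most $2$. If $e$ lies in $P_i$ and $e'$ in $P_j$, then $|i-j|\le4$, so $\chi(i-j)=(-1)^{i-j}$. In the cover we have $\sum(-1)^iP_i=-\sum(-1)^ib_i$. It follows that $\kappa(e,e')=0$ unless $e=b_i$ and $e'=b_j$ with $i-j$ odd. Two such edges are disjoint, and a path of length at most $3$ between them has the form $s_la_ls_{l+1}$. So $\kappa$ is separated and satisfies (a). Finally, $\chi(3)=-1$ and $\chi(4)=\chi(5)=1$, so
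\[
\kappa(a_0,a_4)=-\tfrac12\big(\chi(3)+2\chi(4)+\chi(5)\big)=-1,\qquad
\kappa(b_0,a_4)=\tfrac12\big(\chi(4)+\chi(5)\big)=1.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{nondeg}}
Put $V=\Hom(H_1\otimes H_1,\F_p)$ and $\partial_e=\partial/\partial q_e$. Define elements of $V\otimes R$ by
\[
\theta_e=q_e\partial_e\log Q,\qquad \rho_e=(\theta_e-\sigma\theta_e)/q_e .
\]
These are integral because, by \eqref{MD}, $\theta_e$ is congruent modulo $q_e$ to the element $\ell_e\colon\kappa\mapsto\kappa(e,e)$ of $V$. The $\ell_e$ are linearly independent, as one sees by evaluating on $P_i\otimes P_{i+1}$, then $P_{i-1}\otimes P_{i+1}$, then $P_i\otimes P_i$.

The $p$-torsion of the Jacobian of the Mumford curve is the extension of $H_1/p$ by $\Hom(H_1,\mu_p)$ with Kummer class $Q$. So the curve gives a point of $\mc S_k$ over a finite separable extension of $\hat\Lambda$, at which $\theta$ becomes $d\log Q$ in suitable bases over $\F_p$. The $m$ vectors $\theta_e$ are independent. Hence the $\partial_e$ give a basis of the tangent space of $\mc S_k$, and the point is a generic point. The assertions depend only on the image in the irreducible stack $\mc M_{g,k}$. So we may prove them over $\Lambda$, with $T$ the span of the $\theta_e$.

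The space $T+\sigma T$ is spanned by the $\sigma\theta_e$ and the $\rho_e$. For $f=f_\kappa=\pm Q(\kappa_0)$ and $w\in V\otimes\Lambda$, write $w(f)$ for $w(\kappa_0)$. Then
\begin{equation}\label{rho}
\sigma\theta_e(f)\in q_e^pR,\qquad \rho_e(f)=\partial_e\log f-q_e^{p-1}(\partial_e\log f)^p .
\end{equation}
By Lemma \ref{linear}, the matrix $(\rho_e(f_{e'}))$ is diagonal and invertible modulo $\mathfrak m$. So the $2m$ vectors $\sigma\theta_e,\rho_e$ are independent modulo $\mathfrak m$. This proves (1).

Suppose that (2) fails. The reduced echelon basis of a horizontal subspace has entries in $\Lambda^p$. So there is a vector
\[
w=\sum_e\lambda_e\rho_e+\sum_e\mu_e\,\sigma\theta_e\in V\otimes\Lambda^p,\qquad w\notin\sigma T.
\]
Choose a valuation ring $\mc O$ of $\Lambda^p$ which dominates $k[[q_e^p]]$ and has residue field $k$, for example a lexicographic one. The $\sigma\theta_e$ are part of a basis of $V\otimes\mc O$. After subtracting a $\Lambda^p$-combination of them and rescaling, we may assume that $w\in V\otimes\mc O$ and that its reduction is not in the span of the $\ell_e$.

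The $\sigma\theta_e,\rho_e$ are part of a basis of $V\otimes R$. So the $\lambda_e,\mu_e$ lie in the subring $R\otimes_{k[[q_e^p]]}\mc O$ of $\Lambda$. Reduce modulo the maximal ideal of $\mc O$. We get elements $\lambda_e$ of the graded ring $A=k[q_e]/(q_e^p)$, whose constant terms $c_e$ are not all zero. By \eqref{rho},
\begin{equation}\label{const}
\sum_e\lambda_e\,\rho_e(f_\kappa)\in k\subset A\qquad\text{for every separated }\kappa.
\end{equation}
Write $\lambda_e^{(1)}$ for the linear part of $\lambda_e$.

First apply \eqref{const} to $f_b$, for an edge $b=b_j$. Let $f_b^{(2)}$ be its quadratic part. The terms of degree one show that $\lambda_b^{(1)}$ is a linear combination of $q_b$ and $\sum_ec_e\partial_ef_b^{(2)}$. By Lemma \ref{linear} we deduce:
\begin{equation}\label{noa}
\text{if all $c_{a_i}$ vanish, then no $\lambda_{b_j}^{(1)}$ involves an $a$-variable.}
\end{equation}

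Next apply \eqref{const} to the element of Lemma \ref{cubic}. The terms of degree two give
\[
\sum_ec_e\,\partial_eF_3+\sum_j\lambda_{b_j}^{(1)}\,\partial_{b_j}F_2=0\qquad\text{in }A.
\]
Every monomial of the second sum contains a $b$-variable. We now read off the coefficients of three squarefree monomials, which are non-zero in $A$ for every $p$.
\begin{itemize}
\item The monomial $a_1a_3$ arises only from $a_1a_2a_3$. So $c_{a_2}=0$, and by rotation all $c_{a_i}$ vanish. By \eqref{noa}, the second sum now involves no $a$-variable.
\item The monomial $b_2a_3$ arises only from $b_2s_3a_3$. So $c_{s_3}=0$, and by rotation all $c_{s_i}$ vanish.
\item The monomial $s_3a_3$ arises only from $b_2s_3a_3$ and possibly $s_3a_3s_4$. As $c_{s_4}=0$, we get $c_{b_2}=0$, and by rotation all $c_{b_i}$ vanish.
\end{itemize}
So all $c_e$ vanish, a contradiction. This proves Proposition \ref{nondeg}, and with it Theorem \ref{A}. \qed

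\end{document}
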